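\documentclass[10pt,letterpaper,journal,twocolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\usepackage[noadjust]{cite}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\Ks}{K^{\mathrm{sep}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title{Dense Weierstrass Semigroups,
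the Asymptotic Gain of the Feng-Rao Improvements
and Good Codes with Good Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider curves over $\F_q$ with one distinguished rational point and
$n\to\infty$ other rational points. We call their Weierstrass
semigroups {\it $\kappa$-dense} when the number of non-gaps up to
$\kappa n$ grows linearly with $n$. The Riemann-Roch inequality can
guarantee this only for $\kappa>1/(\sqrt q-1)$, and it is impossible
for $\kappa<1/q$. For $q=u^r$ we construct $\kappa$-dense semigroups
with $\kappa=(2r-1)/(u^{r-1}-1)$. In fixed characteristic the true
threshold is therefore $q^{-1+o(1)}$. We deduce that the designed
parameters of Feng-Rao improved codes cross the
Tsfasman-Vl\u adu\c t-Zink line for every $q=p^r>23^3$ with $r\geq3$.
We also deduce that, over every finite field and for every $t$, there
are asymptotically good linear codes whose first $t$ componentwise
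powers are asymptotically good, with relative distances arbitrarily
close to the largest possible ones. For binary codes, good powers were
known for $t\leq2$.
\end{abstract}

\section{Introduction}

Write $\N_0=\{0,1,2,\dots\}$. By a {\it numerical semigroup} we mean
an additive submonoid $\Lambda$ of $\N_0$ that misses only finitely
many integers. The number of missing integers is its {\it genus}, and
its elements $0=\lambda_0<\lambda_1<\cdots$ are its {\it non-gaps}. We
put
$$\nu_i=\#\{j\in\N_0\mid\lambda_i-\lambda_j\in\Lambda\}.$$

Let $F$ be a function field of genus $g$ with full constant field
$\F_q$, and let $P,P_1,\dots,P_n$ be distinct rational places of $F$.
The pole orders at $P$ of the functions with no other pole form a
numerical semigroup of genus $g$, the {\it Weierstrass semigroup} at
$P$. Choose $f_i\in F$ with pole divisor $\lambda_iP$, and write
$\ev(f)=(f(P_1),\dots,f(P_n))$. The {\it one-point code} $C_i$ has
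parity checks $\ev(f_0),\dots,\ev(f_i)$. Its minimum distance is at
least the {\it order bound} $\min\{\nu_j\mid j>i\}$, which is at least
the {\it Goppa bound} $i+2-g$. Feng and Rao observed that, for a
designed distance $\delta$, only the checks with $\nu_i<\delta$ are
needed: the {\it improved code}
$$\widetilde C(\delta)=\{\ev(f_i)\mid\nu_i<\delta\}^\perp$$
has minimum distance at least $\delta$ \cite{FR}. We use
\cite{HLP,Sti} as general references.

Fix $q$ and let $n$ grow. In terms of the rate $R$ and the relative
distance $\Delta$, the Goppa bound says $R+\Delta\geq1-g/n$. The
Drinfeld-Vl\u adu\c t theorem \cite{DV} states that
$\liminf g/n\geq1/(\sqrt q-1)$. So the most that this estimate can
give is the line
\begin{equation}\label{eq:tvz}
R+\Delta=1-\frac1{\sqrt q-1},
\end{equation}
which is reached when $q$ is a square \cite{TVZ}. We refer to
(\ref{eq:tvz}) as the {\it TVZ line}. Algebraic geometry codes above
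it can be found by choosing the divisor through a counting argument
\cite{Xing}, but their distance is then certified neither by the Goppa
bound nor by the semigroup.

Bras-Amor\'os \cite{BA} showed that the construction of Feng and Rao
removes some check, for some $\delta$, exactly when $\Lambda$ is not
of the form $\{0\}\cup\{i\mid i\geq c\}$. It is natural to ask whether
the saving can be large enough to cross the TVZ line. For the second
tower of Garcia and Stichtenoth it is not. Its semigroups have very
few non-gaps below the genus \cite{PST}, and nothing is saved when
$\delta$ is proportional to $n$ \cite{PT}. Large Riemann-Roch spaces
below the genus were also sought by Ben-Aroya and Ta-Shma \cite{BT},
who used Hermitian curves, for which $q$ grows with $n$.

Our first purpose is to show that, over a fixed field, a curve with
many points can have a great many small non-gaps. For every prime
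power $u$, every $r\geq2$ and $q=u^r$, we construct function fields
with $n\to\infty$ that have at least $n/q^{r-1}$ non-gaps up to
$\kappa n$, where
\begin{equation}\label{eq:kappa}
\kappa=\frac{2r-1}{u^{r-1}-1}.
\end{equation}
For $u=2$ this is about $4\log_2q/q$. No value below $1/q$ is
possible.

Our second purpose is to answer the question above. On these function
fields the codes $\widetilde C(\delta)$ have positive relative
designed distance at every rate below $1-\kappa$. This crosses the TVZ
line for every $q=p^r>23^3$ with $p$ prime and $r\geq3$. As far as we
know, these are the first families whose designed parameters do so.
The crossing takes place at small relative distance, and the
parameters that we prove there are below the Gilbert-Varshamov bound.

What codes from curves offer over random codes is their behavior under
multiplication, and this is our third subject. The {\it $j$-th power}
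$C^{*j}$ of a linear code $C$ is the span of the componentwise
products of $j$ codewords. A family of codes is {\it asymptotically
good} if its lengths are unbounded and its rates and relative
distances are bounded away from zero. The Goppa bound gives good codes
with good $t$-th powers over a field that is large compared with $t$.
Randriambololona \cite{Ra13} obtained good squares over every finite
field and left open the case of higher powers; see also \cite{Ra15}.
To our knowledge even binary cubes were open. We settle the problem
for all fields and all $t$. In the binary case we obtain codes of
positive rate with
$$\Delta(C^{*j})\geq(1-\varepsilon)2^{-j}\qquad(1\leq j\leq t),$$
and the constants $2^{-j}$ cannot be improved.

The curves that we use are not new. They come from the Drinfeld
modules behind the towers of Bassa, Beelen, Garcia and Stichtenoth
\cite{BBGS}, in the most unbalanced case of their construction, where
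the ratio $n/g$ is smallest. The functions that we use are built from
reciprocals of torsion points. These are the Eisenstein series of
weight one, whose products have been studied on the full Drinfeld
modular varieties by Pink \cite{Pink}. Our contribution is to show
that linearly many such products of bounded weight give independent
functions on the curve, with a single pole. The proof is elementary
and does not need the genus.

Section~\ref{sec:dense} introduces dense semigroups and collects what
is known about them. The function fields are defined in
Section~\ref{sec:tower}, and their small non-gaps are counted in
Section~\ref{sec:count}. Section~\ref{sec:improved} deals with the
improved codes and Section~\ref{sec:powers} with powers of codes.

\section{Dense Weierstrass semigroups}
\label{sec:dense}

\begin{definition}
Consider a sequence of function fields over $\F_q$, each with distinct
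rational places $P,P_1,\dots,P_n$, where $n\to\infty$. The Weierstrass
semigroups at $P$ are {\it $\kappa$-dense} if there is $\rho>0$ such
that, for all large $n$,
$$\#\{i\mid\lambda_i\leq\kappa n\}\geq\rho n.$$
\end{definition}

The left side is the dimension of the Riemann-Roch space
$\mL(\lfloor\kappa n\rfloor P)$.

\begin{example}
There are at least $\kappa n-g$ non-gaps up to $\kappa n$. So the
semigroups are $\kappa$-dense whenever $\kappa>\limsup g/n$. By the
Drinfeld-Vl\u adu\c t theorem this argument never reaches
$\kappa\leq1/(\sqrt q-1)$.
\end{example}

\begin{example}
In the second Garcia-Stichtenoth tower over $\F_{u^2}$ one has
$n=(u-1)u^m$ and, by \cite{PST},
$$\Lambda_m=u\Lambda_{m-1}\cup\{i\mid i\geq u^m-u^{\lceil m/2\rceil}\}.$$
By induction only $O(u^{m/2})$ non-gaps are smaller than
$u^m-u^{\lceil m/2\rceil}$. These semigroups are therefore
$\kappa$-dense exactly for $\kappa>1/(u-1)$, as in the previous
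example.
\end{example}

In the other direction we have the argument of Lewittes \cite{Lew}.

\begin{proposition}\label{prop:lewittes}
If a sequence of Weierstrass semigroups over $\F_q$ is
$\kappa$-dense, then $\kappa\geq1/q$.
\end{proposition}

\begin{IEEEproof}
The function $f_1$ takes each value of $\F_q$ at no more than
$\lambda_1$ places, so $n\leq q\lambda_1$. For large $n$ density gives
$\lambda_1\leq\kappa n$.
\end{IEEEproof}

\section{A tower of function fields}
\label{sec:tower}

From now on $u$ is a power of a prime $p$, $r\geq2$, $q=u^r$,
$U=u^{r-1}$, and $\kappa$ is given by (\ref{eq:kappa}). Let
$K=\F_q(z)$ be a rational function field, $\Ks$ a separable closure
and $G=\mathrm{Gal}(\Ks/K)$. Consider the polynomial
$$\phi(X)=X+(z-1)X^{U}-zX^{q}.$$
It is $\F_u$-linear, its derivative is $1$, and $\phi(1)=0$. Up to a
rescaling of $X$, it defines the Drinfeld module of
\cite[Section~4]{BBGS} for the partition $r=(r-1)+1$. The two
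propositions in this section are variants of results in that paper,
and we prove them in the form that we need.

Write $\phi^m$ for the $m$-th iterate of $\phi$ and $M_m\subseteq\Ks$
for its kernel, which has $q^m$ elements. It is a module over
$$R_m=\F_u[T]/(T^m),$$
with $T$ acting as $\phi$. The kernel of $T$ has dimension $r$ over
$\F_u$, so $M_m$ is a sum of $r$ cyclic modules. Counting elements
shows that $M_m$ is free of rank $r$. The action of $G$ on $M_m$ is
$R_m$-linear.

Fix $m\geq2$ and put
$$\mV=\{x\in M_m\mid\phi^{m-1}(x)=1\},\qquad Z=1+TR_m.$$
The set $\mV$ is stable under $G$ and has $q^{m-1}$ elements. The
multiplicative group $Z$ has order $u^{m-1}$ and acts freely on $\mV$.
So $G$ acts on the set of orbits $\mY=\mV/Z$, which has
$$n=U^{m-1}$$
elements.

Extend the degree function of $K$ to $\Ks$. That is, choose a
valuation $v$ above the pole of $z$ with $v(z)=-1$, and put
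$\deg=-v$.

\begin{lemma}\label{lem:degree}
\mbox{}
\begin{enumerate}
\item Every non-zero $x\in M_m$ has $\deg x\geq-1/(U-1)$.
\item There are $x_1=1,x_2,x_3,\dots$ in $\Ks$ such that
$\phi(x_{i+1})=x_i$ and
$$\deg x_i=-(U^{-1}+\dots+U^{-(i-1)})\quad\text{for }i\geq2.$$
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
\begin{enumerate}
\item The three terms of $\phi(x)$ have degrees $\deg x$,
$1+U\deg x$ and $1+q\deg x$. If $x\neq0$ and $\deg x<-1/(U-1)$, the
first is strictly the largest. Then $\deg\phi(x)=\deg x$, and no
iterate of $\phi$ sends $x$ to $0$.
\item Suppose that $-1/(U-1)<\deg y\leq0$. The exponents and the
degrees of the coefficients of $\phi(X)-y$ give the points
$(0,\deg y)$, $(1,0)$, $(U,1)$ and $(q,1)$. The second lies strictly
below the segment joining the first and the third. By the Newton
polygon there is a root of degree $(\deg y-1)/U$, and this number lies
again between $-1/(U-1)$ and $0$. Start from $y=1$ and iterate.
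\end{enumerate}
\end{IEEEproof}

\begin{definition}
Let $\xi=Zx_m\in\mY$. We define $F_m$ as the fixed field of the
stabilizer of $\xi$ in $G$.
\end{definition}

\begin{proposition}\label{prop:ramified}
The group $G$ is transitive on $\mY$, and the pole of $z$ is totally
ramified in the extension $F_m/K$, which has degree $n$. In particular
$\F_q$ is the full constant field of $F_m$.
\end{proposition}

\begin{IEEEproof}
Let $\sigma\in G$ preserve both $\deg$ and $\xi$. Then
$\sigma x_m=ax_m$ with $a\in Z$. Suppose that $a\neq1$, and write
$a=1+cT^i+\cdots$ with $c\in\F_u^*$ and $1\leq i\leq m-1$. Applying
$\phi^{m-1-i}$ gives $\sigma x_{i+1}=x_{i+1}+c$. The left side has
negative degree and the right side has degree $0$, a contradiction. So
$\sigma x_m=x_m$.

Thus $x_m$ lies in the henselization of $F_m$ at the place defined by
$\deg$, which has the same value group as $F_m$. Now
$$\deg x_m=-\frac{1+U+\dots+U^{m-2}}{U^{m-1}}$$
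and the numerator is prime to $p$. Hence the ramification index is at
least $n$. On the other hand $[F_m:K]$ is the size of the orbit of
$\xi$, which is at most $n$.
\end{IEEEproof}

We denote by $P$ the unique place of $F_m$ above the pole of $z$. It
is rational, and $v_P(y)=-n\deg y$ for $y\in F_m$.

\begin{proposition}\label{prop:split}
The zero of $z-1$ splits completely in $F_m/K$.
\end{proposition}

\begin{IEEEproof}
Let $\mathfrak p$ be a place of $\Ks$ above $z=1$. The polynomial
$\phi^m$ has coefficients in $\F_q[z]$, its leading coefficient is a
power of $z$ up to sign, and its derivative is $1$. So the elements of
$M_m$ are integral at $\mathfrak p$ and have distinct reductions.
Therefore the inertia group acts trivially on $M_m$. Modulo
$\mathfrak p$ we have $\phi(X)\equiv X-X^q$, so a Frobenius element
$\sigma$ satisfies
$$\sigma x\equiv x^q\equiv x-\phi(x)\qquad(x\in M_m).$$
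Hence $\sigma$ acts on $M_m$ as the element $1-T$ of $Z$, and the
decomposition group acts trivially on $\mY$.
\end{IEEEproof}

We denote by $P_1,\dots,P_n$ the rational places of $F_m$ above $z=1$.

\section{The number of small non-gaps}
\label{sec:count}

We will first produce many functions on the set of bases of $M_m$, and
then bring them down to $\mY$ in three steps.

\begin{definition}
For $w\in\N_0$, let $H_w$ be the set of elements $y\in\Ks$ that are
integral over $\F_q[z]$ and satisfy
$$\deg\sigma y\leq\frac w{U-1}\qquad\text{for all }\sigma\in G.$$
For a finite $G$-set $S$, let $E_w(S)$ be the set of maps
$h:S\to H_w$ with $h(\sigma s)=\sigma h(s)$ for all $\sigma\in G$ and
$s\in S$.
\end{definition}

Both are vector spaces over $\F_q$, and $H_wH_{w'}\subseteq H_{w+w'}$.
The space $E_w(S)$ has finite dimension, since it is a direct sum of
Riemann-Roch spaces, one for each orbit. By
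Proposition~\ref{prop:ramified}, the map $h\mapsto h(\xi)$ is an
embedding
\begin{equation}\label{eq:embed}
E_{2r-1}(\mY)\hookrightarrow\mL(\lfloor\kappa n\rfloor P).
\end{equation}

\begin{lemma}\label{lem:reciprocal}
If $x\in M_m$ is not zero, then $1/x\in H_1$.
\end{lemma}

\begin{IEEEproof}
The polynomial $\phi^m(X)/X$ has coefficients in $\F_q[z]$ and
constant term $1$, so $1/x$ is integral. The conjugates of $x$ lie in
$M_m$, and Lemma~\ref{lem:degree} bounds their degrees.
\end{IEEEproof}

The next lemma is a standard fact on modular representations.

\begin{lemma}\label{lem:pgroup}
Let a finite $p$-group $\Gamma$ act linearly on a finite-dimensional
vector space $E$ over $\F_q$.
\begin{enumerate}
\item The fixed space satisfies $\dim E^\Gamma\geq\dim E/\#\Gamma$.
\item If $f\in E$ and $\sum_{\gamma\in\Gamma}\gamma f\neq0$, then the
vectors $\gamma f$ are linearly independent.
\end{enumerate}
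\end{lemma}

\begin{IEEEproof}
\begin{enumerate}
\item If $\Gamma=\langle\gamma\rangle$ has order $p$, then
$(\gamma-1)^p=0$, and so $\dim E\leq p\dim\ker(\gamma-1)$. The general
case follows by induction, using a central subgroup of order $p$.
\item The annihilator of $f$ is a left ideal of $\F_q[\Gamma]$. If it
is not zero, it contains a non-zero fixed vector by the first part.
Such a vector is a multiple of $\sum_\gamma\gamma$.
\end{enumerate}
\end{IEEEproof}

In particular, if a $p$-group $\Gamma$ acts on $S$ and commutes with
$G$, then $E_w(S/\Gamma)=E_w(S)^\Gamma$ and
\begin{equation}\label{eq:descent}
\dim E_w(S/\Gamma)\geq\frac{\dim E_w(S)}{\#\Gamma}.
\end{equation}

Let $\mB$ be the set of $R_m$-bases $b=(b_1,\dots,b_r)$ of $M_m$ with
$b_1\in\mV$. Let $\mW$ be the set of tuples $(v_2,\dots,v_r)$ such
that $(1,v_2,\dots,v_r)$ is an $\F_u$-basis of $M_1$. Both are
$G$-sets. Recall that $b$ is a basis of $M_m$ if and only if
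$T^{m-1}b$ is a basis of $M_1$.

\begin{lemma}\label{lem:bases}
$\dim E_r(\mB)\geq q^{r(m-1)}$.
\end{lemma}

\begin{IEEEproof}
Let $\Gamma$ be the group of matrices in $\mathrm{GL}_r(R_m)$ that are
congruent to the identity modulo $T$. It is a $p$-group of order
$q^{r(m-1)}$. It acts freely on $\mB$ on the right and commutes with
$G$. Since $TM_m=M_{m-1}$, the orbit of $b$ is
$$(b_1+M_{m-1})\times\dots\times(b_r+M_{m-1}).$$
By Lemma~\ref{lem:reciprocal}, the map
$$f(b)=\frac1{b_1b_2\cdots b_r}$$
belongs to $E_r(\mB)$. The polynomial $\phi^{m-1}(X)$ is a constant
multiple of $\prod_{y\in M_{m-1}}(X+y)$ and has derivative $1$. Its
logarithmic derivative gives
$$\sum_{y\in M_{m-1}}\frac1{X+y}=\frac1{\phi^{m-1}(X)}.$$
Therefore
$$\sum_{\gamma\in\Gamma}f(b\gamma)
=\prod_{i=1}^r\frac1{\phi^{m-1}(b_i)}\neq0.$$
By Lemma~\ref{lem:pgroup}, the translates of $f$ under $\Gamma$ are
linearly independent.
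\end{IEEEproof}

\begin{lemma}\label{lem:pairs}
$\dim E_r(\mV\times\mW)\geq q^{m-1}$.
\end{lemma}

\begin{IEEEproof}
Let $\Gamma'$ consist of the matrices in $\Gamma$ whose first column
is that of the identity. It has order $q^{(r-1)(m-1)}$. Its orbits on
$\mB$ are the fibers of the $G$-equivariant surjection
$$\mB\to\mV\times\mW,\quad
b\mapsto\bigl(b_1,(T^{m-1}b_2,\dots,T^{m-1}b_r)\bigr).$$
Now use (\ref{eq:descent}) and Lemma~\ref{lem:bases}.
\end{IEEEproof}

The factor $\mW$ is not an orbit of a $p$-group, so
(\ref{eq:descent}) cannot remove it. We remove it at the cost of
raising $w$ by $r-1$.

\begin{lemma}\label{lem:cauchy}
If $m\geq r$, then $\dim E_{2r-1}(\mV)\geq q^{m-1}/q^{r-1}$.
\end{lemma}

\begin{IEEEproof}
Since $\#R_m=u^m\geq q$, we can choose $\mA\subseteq R_m$ with $q-u$
elements. Let $x\in\mV$. The elements $ax$ with $a\in\mA$ are
distinct, and $R_mx\cap M_1=\F_u$. Hence $v+ax$ is a non-zero element
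of $M_m$ for every $v\in M_1\setminus\F_u$. It follows that
$$\left(\frac1{v+ax}\right)_{a\in\mA,\ v\in M_1\setminus\F_u}$$
is a square Cauchy matrix, and so it is invertible.

For $\mathbf a=(a_2,\dots,a_r)\in\mA^{r-1}$ and
$h\in E_r(\mV\times\mW)$ define
$$(\Theta_{\mathbf a}h)(x)=
\sum_{\mathbf v\in\mW}\frac{h(x,\mathbf v)}
{(v_2+a_2x)\cdots(v_r+a_rx)}.$$
This map commutes with $G$. By Lemma~\ref{lem:reciprocal} its values
are in $H_{2r-1}$, so $\Theta_{\mathbf a}h\in E_{2r-1}(\mV)$.

Suppose that $\Theta_{\mathbf a}h=0$ for all $\mathbf a$. Fix $x$, and
extend the vector $(h(x,\mathbf v))_{\mathbf v\in\mW}$ by zero to
$(M_1\setminus\F_u)^{r-1}$. It is annihilated by the $(r-1)$-th tensor
power of the Cauchy matrix, so it is zero. Thus $h=0$. We have
embedded $E_r(\mV\times\mW)$ in the direct sum of $(q-u)^{r-1}$ copies
of $E_{2r-1}(\mV)$, and Lemma~\ref{lem:pairs} gives the result.
\end{IEEEproof}

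\begin{theorem}\label{thm:main}
Let $u$ be a prime power, $r\geq2$, $q=u^r$ and $m\geq r$. The
function field $F_m/\F_q$ has distinct rational places
$P,P_1,\dots,P_n$, with $n=u^{(r-1)(m-1)}$, such that the Weierstrass
semigroup at $P$ satisfies
$$\#\left\{i\ \Big|\ \lambda_i\leq\frac{2r-1}{u^{r-1}-1}\,n\right\}
\geq\frac n{q^{r-1}}.$$
\end{theorem}

\begin{IEEEproof}
The places are those of Propositions~\ref{prop:ramified}
and~\ref{prop:split}. The group $Z$ is a $p$-group of order $u^{m-1}$.
By (\ref{eq:descent}) and Lemma~\ref{lem:cauchy},
$$\dim E_{2r-1}(\mY)\geq\frac{q^{m-1}}{q^{r-1}u^{m-1}}
=\frac n{q^{r-1}}.$$
We conclude by (\ref{eq:embed}).
\end{IEEEproof}

\begin{corollary}
Let $\kappa(q)$ be the infimum of the numbers $\kappa'$ for which
$\kappa'$-dense Weierstrass semigroups exist over $\F_q$. For $p$
prime and $q=p^r$ with $r\geq2$,
$$\frac1q\leq\kappa(q)\leq\frac{p(2r-1)}{q-p}.$$
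In particular $\kappa(q)=q^{-1+o(1)}$ as $r\to\infty$.
\end{corollary}

\begin{IEEEproof}
Combine Proposition~\ref{prop:lewittes} with Theorem~\ref{thm:main}
for $u=p$.
\end{IEEEproof}

The values of our functions can be computed without any calculation in
$F_m$.

\begin{proposition}\label{prop:explicit}
Fix $u$ and $r$ with $\kappa<1$. A generator matrix of a subcode of
$\ev(\mL(\lfloor\kappa n\rfloor P))$ of dimension at least $n/q^{r-1}$
can be computed in deterministic time polynomial in $n$.
\end{proposition}

\begin{IEEEproof}
The dimension estimates above remain valid for the following
subspaces. Take the span of the $\Gamma$-translates of $f$, then its
$\Gamma'$-fixed space, then the span of the $Z$-translates of the
images of this space under the maps $\Theta_{\mathbf a}$, and finally
the $Z$-fixed space of that span.

Reduction modulo a place $\mathfrak p$ above $z=1$ is injective on all
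these spaces. Indeed, the values of such a map $h$ lie in $K(M_m)$,
which is unramified above $z=1$. If $h$ reduces to zero, then by
equivariance $h(s)$ vanishes at all places above $z=1$. So
$h(s)/(z-1)$ is integral over $\F_q[z]$. All its conjugates have
degree at most $\kappa-1<0$, so its norm is zero and $h(s)=0$.

We may therefore do the linear algebra on the reductions. The
reduction of $M_m$ is the kernel of the $m$-th iterate of $X-X^q$. It
lies in the field with $q^{p^a}$ elements, where $p^a$ is the least
power of $p$ that is at least $m$. This field, the set $\mB$ and the
group $\Gamma$ all have size polynomial in $n$. Finally, the reduction
of $h\in E_{2r-1}(\mY)$ is the list of values of $h(\xi)$ at
$P_1,\dots,P_n$.
\end{IEEEproof}

\section{On the redundancy of the codes $\widetilde C(\delta)$}
\label{sec:improved}

Many small non-gaps force almost all the values $\nu_i$ to be large,
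however large the genus is.

\begin{lemma}\label{lem:redundancy}
For every numerical semigroup and all integers $k\geq\delta\geq1$,
$$\#\{i\mid\nu_i<\delta\}\leq
\frac{\lambda_0+\dots+\lambda_{k-1}}{k-\delta+1}.$$
\end{lemma}

\begin{IEEEproof}
Count the pairs $(i,j)$ with $j<k$ and
$\lambda_i-\lambda_j\notin\Lambda$. For $j>0$, the set
$\Lambda\setminus(\lambda_j+\Lambda)$ consists of the smallest non-gap
in each residue class modulo $\lambda_j$, and for $j=0$ it is empty.
So the number of pairs is $\lambda_0+\dots+\lambda_{k-1}$. An index
$i$ with $\nu_i<\delta$ occurs in at least $k-\delta+1$ of them.
\end{IEEEproof}

\begin{theorem}\label{thm:improved}
Let $m\geq r$, $0<\theta<1$ and
$\delta=\lceil\theta n/q^{r-1}\rceil$. The improved code
$\widetilde C(\delta)$ associated with $F_m$, $P$ and $P_1,\dots,P_n$
satisfies
$$R\geq1-\frac\kappa{1-\theta},\qquad
\Delta\geq\frac\delta n\geq\frac\theta{q^{r-1}}.$$
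\end{theorem}

\begin{IEEEproof}
Let $k$ be the number of non-gaps up to $\kappa n$. By
Theorem~\ref{thm:main} we have $k\geq n/q^{r-1}$, so that
$\delta\leq k$ and $k-\delta+1\geq(1-\theta)k$. By
Lemma~\ref{lem:redundancy} the code is defined by at most
$\kappa n/(1-\theta)$ checks. The bound on the distance is that of
Feng and Rao.
\end{IEEEproof}

\begin{corollary}\label{cor:tvz}
Suppose that $r\geq3$ and $u^{r-2}\geq(2r-1)^2$. Then there is a
family of Feng-Rao improved codes over $\F_q$, of unbounded length,
whose rates and relative designed distances stay above two constants
$$R_0>1-\frac1{\sqrt q-1},\qquad\Delta_0>0.$$
This applies to every $q=p^r>23^3$ with $p$ prime and $r\geq3$.
\end{corollary}

\begin{IEEEproof}
The hypothesis says that $2r-1\leq U/\sqrt q$. Hence
$$\frac1\kappa\geq\frac{(U-1)\sqrt q}U>\sqrt q-1,$$
and it suffices to take $\theta$ small in
Theorem~\ref{thm:improved}. For $u=p$ the hypothesis fails only when
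$r=3$ and $p\leq23$, when $r=4$ and $p\leq5$, when $r\in\{5,6\}$ and
$p\leq3$, and when $7\leq r\leq10$ and $p=2$.
\end{IEEEproof}

\begin{example}
Table~\ref{table:gain} compares $1/\kappa$ with $\sqrt q-1$ for some
square fields. Over $\F_{2^{20}}$, for instance, the Goppa bound
certifies a positive relative distance only if the redundancy exceeds
$n/1023$, whatever the curves are. Our improved codes need a
redundancy of only $n/13443$.
\end{example}

\begin{table}
\caption{The value $1/\kappa$, rounded down to one decimal}
\label{table:gain}
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
$q$ & $u$ & $r$ & $\sqrt q-1$ & $1/\kappa$\\ \hline
$7^4$ & $7$ & $4$ & $48$ & $48.8$\\
$2^{12}$ & $2$ & $12$ & $63$ & $89.0$\\
$3^8$ & $3$ & $8$ & $80$ & $145.7$\\
$2^{16}$ & $2$ & $16$ & $255$ & $1057.0$\\
$2^{20}$ & $2$ & $20$ & $1023$ & $13443.2$\\
\hline
\end{tabular}
\end{table}

\begin{remark}
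Under the hypothesis of Corollary~\ref{cor:tvz} the TVZ line is also
crossed at its other end. The evaluation codes
$\ev(\mL(\lfloor\kappa n\rfloor P))$ have rate at least $q^{1-r}$ and
relative designed distance at least $1-\kappa$. Our method gives
nothing of this kind when $q$ is a prime or the square of a prime.
\end{remark}

\section{Good codes with good powers}
\label{sec:powers}

In this section the codes are linear over $\F_u$, where $u$ is any
prime power. We begin with the largest relative distance that a power
can have.

\begin{definition}
For $j\geq1$, consider all homogeneous polynomials
$Q\in\F_u[Y_1,\dots,Y_s]$ of degree $j$, in any number $s$ of
variables, that do not vanish on the whole of $\F_u^s$. We define
$\mu_u(j)$ as the infimum of the proportion of points of $\F_u^s$ at
which $Q$ is not zero.
\end{definition}

The minimum distance of Reed-Muller codes \cite{HLP} gives
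$\mu_u(j)\geq2^{-j}$. For $u=2$ the monomial $Y_1\cdots Y_j$ shows
that equality holds. The value for all $u$ can be read from
\cite{Sor}.

\begin{proposition}\label{prop:upper}
For every sequence of linear codes $C$ over $\F_u$ whose dimension
tends to infinity, $\limsup\Delta(C^{*j})\leq\mu_u(j)$.
\end{proposition}

\begin{IEEEproof}
Let $Q$ be as in the definition, and let $\mu$ be its proportion of
non-zero values. Choose $c_1,\dots,c_s\in C$ independently and
uniformly, and apply $Q$ in each coordinate. The resulting word is in
$C^{*j}$ and has expected relative weight at most $\mu$. On an
information set its coordinates are independent, so the word is
non-zero with probability at least $1-(1-\mu)^k$, where $k=\dim C$.
Hence $\Delta(C^{*j})\leq\mu/(1-(1-\mu)^k)$.
\end{IEEEproof}

To reach this bound we concatenate a code over $\F_q$ with the code of
all $\F_u$-linear forms on $\F_q$. As in the treatment of squares in
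\cite{Ra13}, a product of $j$ codewords is then governed by products
of Frobenius conjugates of $j$ functions. We will see that these can
be arranged to multiply pole orders by about $q^{1-1/j}$. For
$j\geq3$ this factor is larger than $\sqrt q$, and this is why
Theorem~\ref{thm:main} is needed.

For $e=(e_1,\dots,e_j)\in\{0,\dots,r-1\}^j$ we write
$$|e|=u^{e_1}+\dots+u^{e_j}.$$

\begin{lemma}\label{lem:digits}
Suppose that $r\geq j^2$, and put $\ell=\lceil r/j\rceil-j$. For every
$\alpha\in\Z/(q-1)\Z$ there is $s\in\N_0$ such that every $e$ with
$|e|\equiv u^s\alpha$ modulo $q-1$ has all its entries at most
$r-1-\ell$.
\end{lemma}

\begin{IEEEproof}
Regard the entries of $e$ as positions in $\Z/r\Z$. Adding $s$ to all
of them is a bijection between the tuples with $|e|\equiv\alpha$ and
those with $|e|\equiv u^s\alpha$. So it is enough to find $\ell$
cyclically consecutive positions that are avoided by all tuples with
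$|e|\equiv\alpha$. We may assume that such a tuple exists.

Let $S$ be the set of positions of the non-zero digits, in base $u$,
of the representative of $\alpha$ in $\{1,\dots,q-1\}$. Take any $e$
with $|e|\equiv\alpha$. As long as some position occurs $u$ times,
replace these $u$ occurrences by one occurrence of the next position.
This preserves the sum modulo $q-1$ and lowers the number of terms. So
it stops after at most $j-1$ steps, and it stops at the expansion of
the representative of $\alpha$. Hence $\#S\leq j$, and every entry of
$e$ reaches $S$ after at most $j-1$ steps forward.

The set $S$ leaves a run of at least $\lceil r/j\rceil-1$ consecutive
positions free. Only the last $j-1$ positions of that run can be
entries of $e$. The remaining ones, at least $\ell$ in number, are as
required.
\end{IEEEproof}

\begin{theorem}\label{thm:powers}
Let $u$ be a prime power, $t\geq1$ and $0<\varepsilon<1$. There is a
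family of linear codes $C$ over $\F_u$, of unbounded length and with
rate bounded away from zero, such that
$$\Delta(C^{*j})\geq(1-\varepsilon)\mu_u(j)\qquad
\text{for }1\leq j\leq t.$$
Generator matrices can be computed in deterministic time polynomial in
the length.
\end{theorem}

\begin{IEEEproof}
Choose $r\geq\max\{2,t^2\}$ so large that
$4tr\,u^{t-r/t}\leq\varepsilon$. For $j\leq t$ and
$\ell=\lceil r/j\rceil-j$ we then have
\begin{equation}\label{eq:zeros}
j\,u^{r-1-\ell}\kappa=j(2r-1)\frac U{U-1}\,u^{-\ell}\leq\varepsilon.
\end{equation}
In particular $\kappa<1$. For $m\geq r$, let $V$ be a subspace of
$\mL(\lfloor\kappa n\rfloor P)$ of dimension at least $n/q^{r-1}$ over
$\F_q$. It exists by Theorem~\ref{thm:main}, and $\ev(V)$ can be
computed by Proposition~\ref{prop:explicit}. Let $\Tr$ be the trace
from $\F_q$ to $\F_u$, and let $C$ be the code of all words
$$c(f)=\bigl(\Tr(af(P_i))\bigr)_{1\leq i\leq n,\ a\in\F_q},
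\qquad f\in V.$$
Its length is $nq$. Since $\kappa<1$, the map $f\mapsto c(f)$ is
injective, and so the rate is at least $r/q^r$.

Let $c$ be a non-zero word of $C^{*j}$. Write it as a finite sum
$\sum_bc(f_{b,1})*\dots*c(f_{b,j})$ of componentwise products. For
$e\in\{0,\dots,r-1\}^j$ and $\alpha\in\Z/(q-1)\Z$ put
$$\Psi_e=\sum_b\prod_{k=1}^jf_{b,k}^{\,u^{e_k}},\qquad
\Phi_\alpha=\sum_{|e|\equiv\alpha}\Psi_e.$$
The entry $c(i,0)$ is zero. Expanding the traces, for $a\neq0$ we get
\begin{equation}\label{eq:block}
c(i,a)=\sum_\alpha\Phi_\alpha(P_i)\,a^\alpha.
\end{equation}
The maps $a\mapsto a^\alpha$ are linearly independent on $\F_q^*$. So
the block $(c(i,a))_{a\in\F_q}$ is non-zero if and only if
$\Phi_\alpha(P_i)\neq0$ for some $\alpha$. Moreover $c(i,a)^u=c(i,a)$,
and comparing coefficients in (\ref{eq:block}) gives
$$\Phi_{u\alpha}(P_i)=\Phi_\alpha(P_i)^u.$$

Since $c\neq0$, some $\Phi_\alpha$ is non-zero at some $P_i$. The same
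is then true of $\Phi_{u^s\alpha}$ for every $s$. Choose $s$ as in
Lemma~\ref{lem:digits}. The non-zero function $\Phi_{u^s\alpha}$ has
no pole other than $P$, and its pole order is at most
$j\,u^{r-1-\ell}\kappa n$. By (\ref{eq:zeros}) it vanishes at no more
than $\varepsilon n$ of the places $P_i$. Thus at least
$(1-\varepsilon)n$ blocks of $c$ are non-zero.

Finally, $a\mapsto c(i,a)$ is a sum of products of $j$ linear forms on
the $\F_u$-vector space $\F_q$. So every non-zero block has relative
weight at least $\mu_u(j)$.
\end{IEEEproof}

\begin{corollary}
Over every finite field and for every $t$, there is a family of linear
codes $C$ such that $C,C^{*2},\dots,C^{*t}$ are all asymptotically
good.
\end{corollary}

\begin{IEEEproof}
Only the rates of the powers remain to be checked. The $j$-th powers
of the rows of a systematic generator matrix are linearly independent,
so $\dim C^{*j}\geq\dim C$.
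\end{IEEEproof}

\begin{example}
Take $u=2$, $r=31$ and $j=3$. Then $\ell=8$, and the left side of
(\ref{eq:zeros}) is smaller than $3/4$. The proof of
Theorem~\ref{thm:powers} gives binary codes of unbounded length with
$\Delta(C^{*3})\geq1/32$ and rate at least $31\cdot2^{-961}$.
\end{example}

\begin{remark}
By Proposition~\ref{prop:upper}, the distances in
Theorem~\ref{thm:powers} are optimal up to the factor $1-\varepsilon$.
The rates that we prove are extremely small, and we have not tried to
optimize them. The duals of these codes have bounded minimum distance,
because of the concatenation. We do not know whether the dual can be
made asymptotically good at the same time.
\end{remark}

\end{document}
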